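\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\Hpp}{\mathcal{H}_{\mathrm{pp}}}
\newcommand{\us}{\underline{\sigma}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Asymptotic completeness for Yukawa$_2$]{Asymptotic completeness for the renormalized Yukawa$_2$ model with a space cutoff}
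\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for the two-dimensional Yukawa Hamiltonian of Glimm and Jaffe, with a space cutoff and without ultraviolet cutoff, at all energies and all couplings. In particular this Hamiltonian has no singular continuous spectrum. The result follows from a general theorem, valid in any dimension: a Hamiltonian on the Fock space of finitely many massive Bose and Fermi fields is asymptotically complete if it satisfies a first order $N_\tau$ estimate and if the fields obey the free equations outside a bounded region. The proof uses no Mourre estimate, no higher order estimate and no formula for the interaction. It also applies to the exponential interaction in two dimensions.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper is about the large time behavior of a scalar field $\phi$ and a Dirac field $\psi$ in one space dimension, both massive, which are coupled in a bounded region. The formal Hamiltonian is
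\begin{equation}\label{eq:formal}
H(g)=H_0+\int g(x)\,\phi(x):\!\bar\psi(x)\psi(x)\!:dx-\frac{\delta m^2}{2}\int g(x)^2:\!\phi(x)^2\!:dx-E(g),
\end{equation}
where $H_0$ is the free energy and the space cutoff $g$ contains the coupling constant. The constants $\delta m^2$ and $E(g)$ are infinite. This Yukawa$_2$ model is, with $P(\phi)_2$, one of the two classical Hamiltonian models of constructive field theory. Glimm \cite{Gl67} defined \eqref{eq:formal} as a semibounded form. Glimm and Jaffe \cite{GJ70} realized it as a self-adjoint operator with a ground state. In 1972, Dimock \cite{Di72} constructed its asymptotic creation and annihilation operators and located its continuous spectrum. The remaining question of the scattering theory is asymptotic completeness: does every state decay into bound states of $H(g)$ accompanied by free mesons, fermions and antifermions? To our knowledge this question has been open since then. We show that the answer is yes.

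For space-cutoff $P(\phi)_2$ Hamiltonians, asymptotic completeness is a theorem of Derezi\'nski and G\'erard \cite{DG00}, which G\'erard and Panati \cite{GP08,GP09} extended to more general cutoffs and to an abstract class of bosonic Wick polynomials. Related results cover massive Pauli--Fierz models \cite{DG99}, the confined massive Nelson model without ultraviolet cutoff \cite{Am00}, and models with fermions and ultraviolet cutoffs \cite{Am04,AF20}. These proofs go through a Mourre estimate and propagation estimates. They need bounds on commutators of the interaction with second quantized operators, and so they need an expression for the interaction, at least after a dressing transformation. The Yukawa$_2$ interaction has a kernel which is not square integrable, and $H(g)$ is defined as a limit in which the kernel and the counterterms diverge separately.

Our first step is to isolate the little that has to be known about $H(g)$. Two properties survive the ultraviolet limit easily: the $N_\tau$ estimate of Glimm and Jaffe, and the free field equations outside $\supp g$. We show that together they give a pull-through formula whose remainder, placed between two resolvents, has short range. Inside $\supp g$ nothing has to be computed, because the resolvents absorb the commutator with $H(g)$.

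Our second step is to prove completeness from this formula alone. We apply the method of Enss \cite{En78} to the vector-valued one-particle function $k\mapsto a(k)e^{-itH}u$. It shows that, if $u$ is an asymptotic vacuum, only particles of vanishing momentum can escape. Such particles shift the energy by a sum of masses, and these sums form a countable set. A RAGE argument then shows that the spectral measure of $u$ is pure point.

Section \ref{subsec:model} describes the model, Section \ref{subsec:results} contains the results, and Section \ref{subsec:appl} gives further applications. The first step is carried out in Section \ref{sec:local}, the second in Sections \ref{sec:fields} and \ref{sec:AC}.

\subsection{The model}\label{subsec:model}

Let $d\ge1$ and let $\Sigma$ be a finite set of species. Each $\sigma\in\Sigma$ is bosonic or fermionic and has a mass $m_\sigma>0$. Spin components and antiparticles count as separate species. We put
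\[
\fh:=L^2(\R^d\times\Sigma)=\fh_{\mathrm b}\oplus\fh_{\mathrm f},\qquad
\cF:=\Gamma_{\mathrm s}(\fh_{\mathrm b})\otimes\Gamma_{\mathrm a}(\fh_{\mathrm f}),\qquad m:=\min_\sigma m_\sigma,
\]
and denote the vacuum by $\Omega$. The momentum is $k$, the position is $x=i\nabla_k$, and $\jx=(1+x^2)^{1/2}$. Functions of $x$ are identified with their Fourier transforms. With $\omega(k,\sigma)=\omega_\sigma(k)=(k^2+m_\sigma^2)^{1/2}$, let
\[
H_0:=\dG(\omega),\qquad N:=\dG(1),\qquad N_\tau:=\dG(\omega^\tau).
\]
We apply $\dG$ and $\Gamma$ only to operators which preserve the species. For $f\in\fh$ we write $a(f)=\sum_\sigma\int\overline{f(k,\sigma)}a_\sigma(k)\,dk$, and $a^\sharp$ means $a$ or $a^*$. The bosonic operators satisfy the canonical commutation relations, the fermionic ones satisfy the anticommutation relations, and the two kinds commute. We have $\|a^\sharp(f)(N+1)^{-1/2}\|\le C\|f\|$. The space of finite particle vectors with Schwartz wave functions is denoted by $\cF_{\mathrm{fin}}(\cS)$.

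It is convenient to collect the annihilation operators in one map
\[
\ba:\cD(N^{1/2})\to\fh\otimes\cF,\qquad(\ba u)(k,\sigma):=a_\sigma(k)u .
\]
Operators on $\fh$ or on $\cF$ act on $\fh\otimes\cF$ under the same name. Scalar products are linear on the right. Then
\begin{equation}\label{eq:ba}
\langle f\otimes\varphi,\ba u\rangle=\langle\varphi,a(f)u\rangle,\qquad\|b\,\ba u\|^2=\langle u,\dG(b^*b)u\rangle .
\end{equation}

For the Yukawa$_2$ model, $d=1$ and $\Sigma=\{0,+,-\}$. The species $0$ is bosonic, the species $\pm$ are fermionic, and $m_+=m_-$. Let $\alpha,\beta$ be anticommuting hermitian $2\times2$ matrices with square $1$. Let $w_\pm(k)$ be the unit eigenvectors of $\alpha k+\beta m_+$, with eigenvalues $\pm\omega_+(k)$, obtained by projecting a fixed eigenvector of $\beta$ with eigenvalue $\pm1$ and normalizing. They are smooth with bounded derivatives. The time zero fields are
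\begin{align*}
\phi(F)&=2^{-1/2}\big(a_0^*(\omega_0^{-1/2}F)+a_0(\omega_0^{-1/2}\bar F)\big),\qquad
\pi(F)=i2^{-1/2}\big(a_0^*(\omega_0^{1/2}F)-a_0(\omega_0^{1/2}\bar F)\big),\\
\psi(x)&=(2\pi)^{-1/2}\int e^{ikx}\big(w_+(k)a_+(k)+w_-(k)a_-^*(-k)\big)dk,\qquad\bar\psi=\psi^*\beta,
\end{align*}
where $\bar F$ is the complex conjugate in position space.

Let $0\le g\in C_0^\infty(\R)$. Let $\eta$ be an even real Schwartz function with $\eta(0)=1$, or the indicator function of $[-1,1]$. For $\kappa\ge1$, the fields $\phi_\kappa$, $\psi_\kappa$ are defined by inserting the factor $\eta_\kappa(k)=\eta(k/\kappa)$. The cutoff Hamiltonian is
\[
H_\kappa:=H_0+\int g(x)\,\phi_\kappa(x):\!\bar\psi_\kappa(x)\psi_\kappa(x)\!:dx-\frac{\delta m_\kappa^2}{2}\int g(x)^2:\!\phi(x)^2\!:dx-E_\kappa .
\]
Here $\delta m_\kappa^2$ and $E_\kappa$ are the logarithmically divergent constants of second order perturbation theory, as in \cite{GJ70}. Their values play no role below. We use the following results of Glimm and Jaffe \cite{GJ70}; see also \cite{GJ71,GJ85}.
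\begin{itemize}
\item[(Y1)] $H_\kappa$ is essentially self-adjoint on $\cF_{\mathrm{fin}}(\cS)$.
\item[(Y2)] For $0<\tau<1$ there are constants $C,c$, independent of $\kappa$, with $N_\tau+1\le C(H_\kappa+c)$.
\item[(Y3)] As $\kappa\to\infty$, the resolvents of $H_\kappa$ converge in norm to those of a self-adjoint operator $H(g)$.
\end{itemize}
The operator $H(g)$ is the renormalized Yukawa$_2$ Hamiltonian.

\subsection{Results}\label{subsec:results}

Let $H$ be a semibounded self-adjoint operator on $\cF$. We always add a constant so that $\inf\sigma(H)=0$. Let $\sigma_{\mathrm{pp}}(H)$ be the set of its eigenvalues and $\Hpp$ the closed span of its eigenvectors. Put
\[
a_t^\sharp(f):=e^{itH}a^\sharp(e^{-it\omega}f)e^{-itH}.
\]
Following \cite{DG00}, we call $H$ \emph{asymptotically complete} if the two statements below hold for both signs.
\begin{itemize}
\item[(i)] For $f\in\fh$ and $u\in\cD(H^{1/2})$, the norm limits $a_\pm^\sharp(f)u:=\lim_{t\to\pm\infty}a_t^\sharp(f)u$ exist.
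\item[(ii)] For eigenvectors $u$ of $H$ and $f_1,\dots,f_n$ compactly supported in $k$, the formula
\begin{equation}\label{eq:W}
W^\pm\big(u\otimes a^*(f_1)\cdots a^*(f_n)\Omega\big):=a_\pm^*(f_1)\cdots a_\pm^*(f_n)u
\end{equation}
makes sense and defines a unitary operator $W^\pm:\Hpp\otimes\cF\to\cF$, which satisfies $HW^\pm=W^\pm(H|_{\Hpp}\otimes1+1\otimes H_0)$.
\end{itemize}
From now on, a subscript $\pm$ on $a^\sharp$ refers to these limits, except in \eqref{eq:invert} below. The set of thresholds is
\[
\cT:=\{\lambda+m_{\sigma_1}+\dots+m_{\sigma_n}:\ \lambda\in\sigma_{\mathrm{pp}}(H),\ n\ge1,\ \sigma_j\in\Sigma\}.
\]

\begin{theorem}[Asymptotic completeness for Yukawa$_2$]\label{th:Y}
For all positive masses and all $0\le g\in C_0^\infty(\R)$, the Hamiltonian $H(g)$ is asymptotically complete. In particular the scattering operator $(W^+)^*W^-$ is unitary. Moreover $H(g)$ has the spectral properties {\rm(b)} and {\rm(c)} of Theorem \ref{th:AC}.
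\end{theorem}

We deduce this from a general criterion with two hypotheses. Throughout, $R:=(H+1)^{-1}$ and cutoff functions $\chi$ are real valued.
\begin{itemize}
\item[(H1)] For some $\tau>0$, $\cD(H^{1/2})\subset\cD(N_\tau^{1/2})$ and $N_\tau\le C(H+1)$.
\item[(H2)] There is $s>1$ such that, for all $\chi\in C_0^\infty(\R^d)$ and $u\in\cD(N^{1/2})$, the vector
\begin{equation}\label{eq:K}
\bK_\chi u:=\chi(k)\big(\ba Ru-R\,\ba u+\omega R\,\ba Ru\big)\in\fh\otimes\cF
\end{equation}
satisfies $\|\jx^s\bK_\chi u\|\le C_\chi\|u\|$.
\end{itemize}
Formally $\bK_\chi=\chi R[H-H_0,\ba]R$, so (H2) is a short-range condition. Its statement does not involve the difference $H-H_0$. Note that (H1) implies $N\le C(H+1)$.

\begin{theorem}[A criterion for completeness]\label{th:AC}
Assume {\rm(H1)} and {\rm(H2)}. Then:
\begin{itemize}
\item[(a)] $H$ is asymptotically complete.
\item[(b)] $\cT$ is closed and countable. Each compact subset of $\R\setminus\cT$ contains only finitely many eigenvalues of $H$, counted with multiplicity.
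\item[(c)] $H$ has no singular continuous spectrum, $\sigma_{\mathrm{ess}}(H)=[m,\infty)$, and $0$ is an eigenvalue.
\end{itemize}
\end{theorem}

For local interactions the second hypothesis is automatic. By a \emph{system of fields} we mean a map
\[
\Phi(F)=a^*(X(k)F)+a(Y(k)\bar F),\qquad F\in\cS(\R^d;\C^L),
\]
such that $a^*(f)=\Phi(Z(k)f)$ for all Schwartz $f\in\fh$. Here $X,Y,Z$ are smooth matrix functions which are polynomially bounded together with their derivatives. The fields $(\phi,\pi,\psi,\psi^*)$, smeared linearly, form such a system. Indeed the creation operators of the species $0,+,-$ are given by
\begin{equation}\label{eq:invert}
\begin{gathered}
a_0^*(f)=2^{-1/2}\big(\phi(\omega_0^{1/2}f)-i\pi(\omega_0^{-1/2}f)\big),\\
a_+^*(f)=\psi^*\big(w_+(k)f\big),\qquad a_-^*(f)=\psi\big(\overline{w_-(-k)}f\big).
\end{gathered}
\end{equation}
Put $\Phi'(F):=[H_0,\Phi(F)]=a^*(\omega XF)-a(\omega Y\bar F)$. An operator $H$ satisfying (H1) is called \emph{free at infinity} if, for some system of fields and some $r_0>0$,
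\begin{equation}\label{eq:free}
\langle Hu,\Phi(F)v\rangle-\langle\Phi(F)^*u,Hv\rangle=\langle u,\Phi'(F)v\rangle,\qquad u,v\in\cD(H),
\end{equation}
for every Schwartz function $F$ which vanishes on $\{|x|\le r_0\}$.

\begin{theorem}[Local interactions]\label{th:local}
If $H$ satisfies {\rm(H1)} and is free at infinity, then it satisfies {\rm(H2)}. Hence all conclusions of Theorem \ref{th:AC} hold.
\end{theorem}

None of these results needs a small coupling or a bound on the energy. They do need positive masses, a localized interaction and the Fock representation. We make no claim about the limit $g\to\mathrm{const}$.

\subsection{Applications to other models}\label{subsec:appl}

Consider one scalar field, and realize $\cF$ as an $L^2$ space on which the $\phi(F)$ act by multiplication.

\begin{corollary}\label{cor:bose}
Let $V=V_+-V_-$ be a real function which is measurable with respect to the fields $\phi(F)$, $\supp F\subset\{|x|<r_0\}$. Suppose that $\cD(H_0^{1/2})\cap\cD(V_+^{1/2})$ is dense and that $V_-\le\theta H_0+C$ with $\theta<1$. Then the form sum $H_0+V$ satisfies the conclusions of Theorem \ref{th:AC}.
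\end{corollary}

For $P(\phi)_2$ with compactly supported cutoff this is known \cite{GP08}. A case outside the polynomial framework of \cite{DG00,GP09} is the model of H{\o}egh-Krohn \cite{HK71}, in which $d=1$ and
\[
V=\int_{|x|\le r}\int:\!e^{\gamma\phi(x)}\!:d\nu(\gamma)\,dx,
\]
with $\nu$ a finite positive measure of compact support in $(-\sqrt{2\pi},\sqrt{2\pi})$. Here $V\ge0$ is square integrable \cite{HK71}. The total set of vectors $e^{i\phi(F)}\Omega$, with $F\in\cS$ real, lies in both form domains. So this model is asymptotically complete.

Theorem \ref{th:AC} also applies to nonlocal interactions, such as those of the Fermi theory. Take $d=3$ and an even number $n\ge4$ of massive spin $1/2$ fermion fields $b_1,\dots,b_n$, with momentum and spin variables $\xi_i$. Let $H_I$ be a finite sum of terms $H_I(G)+\mathrm{h.c.}$, where
\[
H_I(G)=\int G(\xi_1,\dots,\xi_n)\,b_1^\sharp(\xi_1)\cdots b_n^\sharp(\xi_n)\,d\xi_1\cdots d\xi_n .
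\]
Put $\mathrm h_i:=\prod_{j=1}^3(k_{i,j}^2+x_{i,j}^2)$.

\begin{corollary}\label{cor:fermi}
Fix an index $i_0$, $s>1$ and $\rho>\frac12-\frac1{n-1}$. Suppose that $\langle x_i\rangle^s\prod_{l\notin\{i,i_0\}}\mathrm h_l^\rho\,G\in L^2$ for each kernel $G$ and each $i$. Then $H_0+H_I$ satisfies the conclusions of Theorem \ref{th:AC}.
\end{corollary}

\section{Locality and the short-range condition}\label{sec:local}

This section reduces all the results to Theorem \ref{th:AC}. We prove Theorem \ref{th:local} first and then check the hypotheses in each model.

Assume (H1). Then $a^\sharp(f)R^{1/2}$ and $R^{1/2}a^\sharp(f)$ extend to bounded operators of norm at most $C\|f\|$. For $f\in\cD(\omega)$ we can therefore define the bounded operator
\begin{equation}\label{eq:Kf}
K(f):=a(f)R-Ra(f)+Ra(\omega f)R .
\end{equation}
By \eqref{eq:ba},
\begin{equation}\label{eq:KK}
\langle f\otimes\varphi,\bK_\chi u\rangle=\langle\varphi,K(\chi f)u\rangle .
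\end{equation}

\subsection{Local interactions}

\begin{proof}[Proof of Theorem \ref{th:local}]
For Schwartz $F$ let
\[
D(F):=\Phi(F)R-R\,\Phi(F)-R\,\Phi'(F)R .
\]
This is linear in $F$. By (H1) there is $M$ with $\|D(F)\|\le C\|\langle k\rangle^MF\|$. By \eqref{eq:free}, $D(F)=0$ if $F$ vanishes on $\{|x|\le r_0\}$. So if $j\in C_0^\infty(\R^d)$ equals $1$ on this ball, then $D(F)=D(j(x)F)$ for all $F$.

Take $F=Z\chi f$ with $f$ Schwartz. Then $XF=\chi f$ and $Y\bar F=0$. Hence $\Phi(F)=a^*(\chi f)$, $\Phi'(F)=a^*(\omega\chi f)$ and $D(F)=-K(\chi f)^*$. It follows that
\[
\|K(\chi\jx^2f)\|\le C\|Tf\|,\qquad T:=\langle k\rangle^Mj(x)Z(k)\chi(k)\jx^2 .
\]
The operator $T$ has a Schwartz integral kernel, so it is Hilbert--Schmidt. Let $(e_l)$ be the basis of $\fh$ formed by the Hermite functions. Then
\[
\sum_l\|K(\chi\jx^2e_l)u\|^2\le C\|T\|_{\mathrm{HS}}^2\|u\|^2 .
\]
The span of the $e_l$ is a core for $\jx^2$. By \eqref{eq:KK}, the vector $\bK_\chi u$ thus belongs to $\cD(\jx^2)$, and the left side equals $\|\jx^2\bK_\chi u\|^2$. This is (H2) with $s=2$.
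\end{proof}

\subsection{The Yukawa Hamiltonian}

Theorem \ref{th:Y} follows from Theorems \ref{th:AC} and \ref{th:local} and the next proposition.

\begin{proposition}
$H(g)$ satisfies {\rm(H1)} and is free at infinity.
\end{proposition}

\begin{proof}
Let $\Phi$ be the system $(\phi,\pi,\psi,\psi^*)$. Choose $r_0$ with $\supp g\subset[-r_0+1,r_0-1]$, and let $F$ be a Schwartz function vanishing on $[-r_0,r_0]$. We first note that
\begin{equation}\label{eq:small}
\sup_{x\in\supp g}|(\eta_\kappa F)(x)|=O(\kappa^{-2}).
\end{equation}
If $\eta$ is Schwartz, this holds because the convolution kernel of $\eta_\kappa$ has $L^1$ norm $O(\kappa^{-2})$ outside $[-1,1]$. For the sharp cutoff it follows from $\|\eta_\kappa F-F\|_\infty\le\int_{|k|>\kappa}|\hat F|$.

Let $Q_\kappa:=[H_\kappa-H_0,\Phi(F)]$, as a form on $\cF_{\mathrm{fin}}(\cS)$. The counterterms do not contribute to it, since $g^2F=0$. The Yukawa term is even in the Fermi fields. By the canonical relations, $Q_\kappa$ is therefore a fixed linear combination of terms
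\[
\int g(x)\,(\eta_\kappa F_l)(x):\!A_\kappa(x)A'_\kappa(x)\!:dx,
\]
where $F_l$ is a component of $F$ and $A_\kappa,A'_\kappa$ are components of $\phi_\kappa,\psi_\kappa,\psi_\kappa^*$. Each of these fields is a sum of two operators $a^\sharp(h)$ with $\|h\|\le C\kappa^{1/2}$. Hence \eqref{eq:small} gives
\[
|Q_\kappa(u,v)|\le C\kappa^{-1}\|(N+1)^{1/2}u\|\,\|(N+1)^{1/2}v\| .
\]
By (Y1) and (Y2), the identity
\begin{equation}\label{eq:freek}
\langle H_\kappa u,\Phi(F)v\rangle-\langle\Phi(F)^*u,H_\kappa v\rangle=\langle u,\Phi'(F)v\rangle+Q_\kappa(u,v)
\end{equation}
extends from $\cF_{\mathrm{fin}}(\cS)$ to all $u,v\in\cD(H_\kappa)$.

For $u\in\cD(H(g))$ put $u_\kappa:=(H_\kappa+c)^{-1}(H(g)+c)u$. By (Y3), $u_\kappa\to u$ and $H_\kappa u_\kappa\to H(g)u$ in norm. By (Y2), $N_\tau^{1/2}u_\kappa$ is bounded. Hence $u\in\cD(N_\tau^{1/2})$ and
\[
\|N_\tau^{1/2}u\|^2\le\liminf_\kappa\|N_\tau^{1/2}u_\kappa\|^2\le C\langle u,(H(g)+c)u\rangle .
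\]
This extends to the form domain and proves (H1). Also $a^\sharp(h)u_\kappa$ is bounded, so it converges weakly to $a^\sharp(h)u$ for every $h\in\fh$. Now insert $u_\kappa$ and $v_\kappa$ in \eqref{eq:freek}. In each scalar product, one factor converges in norm and the other weakly. The last term tends to zero. In the limit we obtain \eqref{eq:free}.
\end{proof}

\subsection{The other models}

\begin{proof}[Proof of Corollary \ref{cor:bose}]
The bound on $V_-$ gives (H1) with $\tau=1$. Let $\Phi$ be the system $(\phi,\pi)$. By linearity it is enough to check \eqref{eq:free} for real $F$ vanishing on $\{|x|\le r_0\}$. The Weyl operator $S_t=e^{it\Phi(F)}$ then commutes with $V$. It preserves $\cD(H_0^{1/2})$, and $S_t^*H_0S_t=H_0+it\Phi'(F)+c_Ft^2$ as forms, with a constant $c_F$. So the same identity holds for the form sum $H$. For $u,v\in\cD(H)$ it gives
\[
\langle Hu,S_tv\rangle=\langle S_t^*u,Hv\rangle+\langle S_t^*u,(it\Phi'(F)+c_Ft^2)v\rangle .
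\]
Differentiating at $t=0$ yields \eqref{eq:free}. Now apply Theorem \ref{th:local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fermi}]
We use the interpolated $N_\tau$ estimate of Alvarez, Faupin and Guillot \cite[Section 2.2]{AFG19}. For $\rho>\frac12-\frac1{n-1}$ it provides $\theta<1$ such that
\begin{equation}\label{eq:AFG}
\|H_I(G)(H_0+1)^{-\theta}\|\le C\Big\|\prod_{l\ne l_0}\mathrm h_l^\rho\,G\Big\|_2
\end{equation}
for every monomial in at most $n$ distinct massive fermion fields and any one of its indices $l_0$. By the assumption with $i=i_0$, the operator $H_I$ is infinitesimally $H_0$-bounded. Thus $\cD(H)=\cD(H_0)$ and (H1) holds.

Since $n$ is even, $[H_I,b_i(\xi_i)]$ is a finite sum of monomials in the other $n-1$ fields. Their kernels are $\pm G$ or $\pm\bar G$ with $\xi_i$ frozen. Let $\mathcal X$ be the Hilbert space of kernels $G'$ in the other variables with norm $\|\prod_{l\notin\{i,i_0\}}\mathrm h_l^\rho G'\|_2$. By \eqref{eq:AFG}, the linear map $G'\mapsto RH_I(G')Ru$ from $\mathcal X$ to $\cF$ has norm at most $C\|u\|$. We tensor it with the identity in the variable $\xi_i$ and apply it to $\langle x_i\rangle^sG$ or $\langle x_i\rangle^s\bar G$. This bounds $\|\jx^sR[H_I,\ba]Ru\|$ by $C\|u\|$. Since $\jx^s\chi(k)\jx^{-s}$ is bounded, (H2) follows.
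\end{proof}

\section{Asymptotic fields}\label{sec:fields}

In the rest of the paper we assume (H1) and (H2), and we write $P_E:=\one_{(-\infty,E]}(H)$. Here we construct the asymptotic fields and show that they generate $\cF$ from their vacua. The scheme is the usual one \cite{HK68,Di72,DG99}. We give the details because the hypotheses control the commutator with $H$ only between resolvents.

\subsection{Existence}

We begin with a standard estimate for one free particle.

\begin{lemma}\label{lm:free}
Let $e\in\R^d$ be a unit vector and $\chi\in C_0^\infty(\{k:e\cdot k>0\})$. For $t\ge0$ and $r\ge1$,
\[
\big\|\one_{\{\pm e\cdot x\ge r\}}\,e^{\pm it\omega}\chi(k)\jx^{-s}\big\|\le C(r+t)^{-s}.
\]
Moreover $\|\jx^{-s}e^{-it\omega}f\|\le C_f(1+|t|)^{-s}$ for $t\in\R$ and $f\in C_0^\infty((\R^d\setminus\{0\})\times\Sigma)$.
\end{lemma}

\begin{proof}
We fix a species and take the upper sign; the lower sign is symmetric. There is $c>0$ with $e\cdot\nabla\omega\ge c$ on $\supp\chi$. The kernel of $e^{it\omega}\chi(k)$ is
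\[
(2\pi)^{-d}\int e^{ik\cdot(x-y)+it\omega(k)}\chi(k)\,dk .
\]
Let $e\cdot x\ge r$ and $|y|\le(r+ct)/2$. Then the gradient $x-y+t\nabla\omega$ of the phase has length at least $(r+ct)/2$. Since $|\nabla\omega|\le1$, its length is also at least $c'(|x-y|+r+t)$ for some $c'>0$. Integration by parts bounds the kernel by $C_n(|x-y|+r+t)^{-n}$ for every $n$, and Schur's test applies. On the remaining set $|y|>(r+ct)/2$, the weight $\langle y\rangle^{-s}$ gives the bound.

For the last claim, choose $c>0$ with $|\nabla\omega|\ge2c$ on $\supp f$. On $|x|\le c|t|$ integrate by parts, and on $|x|>c|t|$ use the weight.
\end{proof}

\begin{proposition}\label{prop:fields}
The limits $a_\pm^\sharp(f)u$ exist for $f\in\fh$ and $u\in\cD(H^{1/2})$, and
\begin{equation}\label{eq:cov}
\|a_\pm^\sharp(f)R^{1/2}\|\le C\|f\|,\qquad e^{itH}a_\pm^\sharp(f)=a_\pm^\sharp(e^{it\omega}f)e^{itH}.
\end{equation}
If $\omega\le\Lambda$ on $\supp f$, then
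\begin{equation}\label{eq:transfer}
a_\pm^*(f)\Ran P_E\subset\Ran P_{E+\Lambda},\qquad a_\pm(f)\Ran P_E\subset\Ran P_{E-m}.
\end{equation}
For compactly supported $f$, the operators $a_\pm^\sharp(f)$ satisfy on $\bigcup_E\Ran P_E$ the same canonical relations as the $a^\sharp(f)$.
\end{proposition}

\begin{proof}
Let first $f\in C_0^\infty((\R^d\setminus\{0\})\times\Sigma)$ and $f_t:=e^{-it\omega}f$. Choose $\chi=1$ on $\supp f$. By (H2), \eqref{eq:KK} and Lemma \ref{lm:free},
\[
\|K(f_t)\|\le C\|\jx^{-s}f_t\|\le C(1+|t|)^{-s}.
\]
Since $HR=1-R$, we have in the weak sense, for any $f\in\cD(\omega)$,
\begin{equation}\label{eq:cook}
\frac d{dt}\,Ra_t(f)R=ie^{itH}K(f_t)e^{-itH}.
\end{equation}
So $Ra_t^\sharp(f)R$ converges in norm as $t\to\pm\infty$. To remove the resolvent on the left, we rewrite \eqref{eq:Kf} and its adjoint as
\begin{align*}
a(f)u&=Ra(f)(H+1)u-Ra(\omega f)u+K(f)(H+1)u,\\
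a^*(f)u&=Ra^*(f)(H+1)u+Ra^*(\omega f)u-K(f)^*(H+1)u .
\end{align*}
Take $u\in\cD(H^2)$, replace $(f,u)$ by $(f_t,e^{-itH}u)$ and apply $e^{itH}$. In each line the first two terms on the right converge and the third tends to zero. Since $\|a_t^\sharp(f)R^{1/2}\|\le C\|f\|$ uniformly in $t$, the limits exist for all $f\in\fh$ and $u\in\cD(H^{1/2})$. The relations \eqref{eq:cov} are then immediate.

Let $u\in\Ran P_E$ and $\omega\le\Lambda$ on $\supp f$. By \eqref{eq:cov}, the orbits of $a_\pm^*(f)u$ and $a_\pm(f)u$ under $e^{itH}$ extend to the entire functions
\[
z\mapsto a_\pm^*(e^{iz\omega}f)e^{izH}u,\qquad z\mapsto a_\pm(e^{i\bar z\omega}f)e^{izH}u .
\]
At $z=-iy$ with $y>0$, this gives $\|e^{yH}a_\pm^*(f)u\|\le Ce^{y(E+\Lambda)}$ and $\|e^{yH}a_\pm(f)u\|\le Ce^{y(E-m)}$. Letting $y\to\infty$ proves \eqref{eq:transfer}. Finally, the canonical relations hold for $a_t^\sharp$ as forms on $\cD(H^{1/2})$. They pass to the limit, and by \eqref{eq:transfer} they become operator identities on $\bigcup_E\Ran P_E$.
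\end{proof}

\subsection{Asymptotic vacua}

Let
\[
\cK_E^\pm:=\{u\in\Ran P_E:\ a_\pm(f)u=0\text{ for all }f\in\fh\},\qquad\cK^\pm:=\overline{\textstyle\bigcup_E\cK_E^\pm}.
\]
By \eqref{eq:cov} these spaces are closed and invariant under $e^{itH}$, so they reduce $H$.

\begin{proposition}\label{prop:fock}
We have $\Hpp\subset\cK^\pm$. Formula \eqref{eq:W}, with $u\in\bigcup_E\cK_E^\pm$, defines a unitary operator from $\cK^\pm\otimes\cF$ onto $\cF$. It intertwines $H|_{\cK^\pm}\otimes1+1\otimes H_0$ with $H$.
\end{proposition}

\begin{proof}
If $u$ is an eigenvector, then $\|a_t(f)u\|=\|a(e^{-it\omega}f)u\|$. This tends to zero, because $e^{-it\omega}f\to0$ weakly and $h\mapsto a(h)u$ is an antilinear Hilbert--Schmidt map. Hence $\Hpp\subset\cK^\pm$.

The canonical relations show that \eqref{eq:W} defines an isometry, and \eqref{eq:cov} gives the intertwining property. So the orthogonal complement $\mathcal M$ of the range reduces $H$. Suppose that $\mathcal M\ne\{0\}$, let $E_1:=\inf\sigma(H|_{\mathcal M})$, and pick $0\ne u\in\mathcal M\cap\Ran P_{E_1+m/2}$. Let $f$ be compactly supported. The operator $a_\pm^*(f)$ preserves the span of the vectors \eqref{eq:W}, so $a_\pm(f)u\in\mathcal M$. By \eqref{eq:transfer} this vector lies in $\Ran P_{E_1-m/2}$, so it is zero. Thus $u\in\cK^\pm$. But $\cK^\pm$ is contained in the range, a contradiction.
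\end{proof}

\section{Asymptotic completeness}\label{sec:AC}

It remains to show that $\cK^\pm\subset\Hpp$. Section \ref{subsec:fast} shows that, in an asymptotic vacuum, particles with momentum bounded away from zero stay near the origin. Section \ref{subsec:slow} describes the effect of removing the slow particles. Section \ref{subsec:compact} contains the compactness argument, and Section \ref{subsec:proof} concludes.

\subsection{Fast particles}\label{subsec:fast}

The next proof uses the incoming and outgoing decomposition of Enss \cite{En78}. Duhamel formulas from both directions of time are used in a similar way for nonlinear Schr\"odinger equations in \cite{Ta07}.

\begin{proposition}\label{prop:fast}
Let $\chi\in C_0^\infty(\R^d\setminus\{0\})$ and $E\ge0$. There is $C$ such that, for all $u\in\cK_E^\pm$ and $r\ge\sqrt d$,
\begin{equation}\label{eq:fast}
\limsup_{t\to\pm\infty}\big\|\one_{\{|x|\ge r\}}\chi(k)\,\ba\,e^{-itH}u\big\|\le Cr^{1-s}\|u\| .
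\end{equation}
\end{proposition}

\begin{proof}
We take the upper sign. For the lower sign, reverse the time and exchange the two half-spaces below. Put $u_t:=e^{-itH}u$. By \eqref{eq:K},
\[
\chi\ba u_t=\chi R\,\ba(H+1)u_t-\omega\chi R\,\ba u_t+\bK_\chi(H+1)u_t .
\]
By (H2) the last term contributes at most $Cr^{-s}\|u\|$. Moreover $(H+1)u\in\cK_E^+$, and each $\omega_\sigma\chi$ is a cutoff of the same kind as $\chi$. So it suffices to prove \eqref{eq:fast} with $R\,\ba$ in place of $\ba$.

By a partition of unity we may assume that there is an orthonormal basis $e_1,\dots,e_d$ with $e_j\cdot k>0$ on $\supp\chi$ for all $j$. The set $\{|x|\ge r\}$ is covered by the half-spaces $\{\pm e_j\cdot x\ge r'\}$, where $r'=r/\sqrt d$. Fix $e=e_j$, choose $\tilde\chi\in C_0^\infty$ with $\chi\tilde\chi=\chi$, and let
\[
v(t):=\chi Re^{itH}\ba u_t,\qquad J(t):=e^{itH}\bK_{\tilde\chi}(H+1)u_t .
\]
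The function $v$ is bounded by (H1), and $\|\jx^sJ(t)\|\le C\|u\|$ by (H2). We have
\[
\langle f\otimes\varphi,e^{it\omega}v(t)\rangle=\langle\varphi,Ra_t(\chi f)u\rangle .
\]
Since $u\in\cK_E^+$, this shows that $e^{it\omega}v(t)\to0$ weakly as $t\to+\infty$. By \eqref{eq:cook} and \eqref{eq:KK}, it also shows that the weak derivative of $e^{it\omega}v(t)$ is $ie^{it\omega}\chi J(t)$. Therefore
\begin{align}
v(t)&=-i\,\operatorname*{w-lim}_{T\to\infty}\int_t^Te^{i(t'-t)\omega}\chi J(t')\,dt',\label{eq:future}\\
v(t)&=e^{-it\omega}v(0)+i\int_0^te^{-i(t-t')\omega}\chi J(t')\,dt'.\label{eq:past}
\end{align}
Multiply \eqref{eq:future} by $\one_{\{e\cdot x\ge r'\}}$ and \eqref{eq:past} by $\one_{\{-e\cdot x\ge r'\}}$. By Lemma \ref{lm:free}, both integrals are then bounded by
\[
C\|u\|\int_0^\infty(r'+t')^{-s}dt'\le Cr^{1-s}\|u\| .
\]
The same lemma and a density argument show that $\one_{\{-e\cdot x\ge r'\}}e^{-it\omega}\chi\to0$ strongly as $t\to+\infty$. So the first term of \eqref{eq:past} does not contribute to the upper limit.
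\end{proof}

\subsection{Slow particles}\label{subsec:slow}

For $0<\eps\le1$ let $p_\eps:=\one_{\{|k|<\eps\}}$. Let $\Pi_\ell:=\one_{\{N\le\ell\}}$, and $R_c:=(H+c)^{-1}$ for $c\ge1$. To a word $\us=(\sigma_1,\dots,\sigma_n)\in\Sigma^n$, $n\ge0$, we attach the mass $\mu(\us):=m_{\sigma_1}+\dots+m_{\sigma_n}$. We also attach two maps from finite particle vectors to $L^2(\R^{dn})\otimes\cF$:
\begin{gather*}
(A_\eps^{\us}u)(k_1,\dots,k_n):=p_\eps(k_1)\cdots p_\eps(k_n)\,a_{\sigma_n}(k_n)\cdots a_{\sigma_1}(k_1)u,\\
U_\eps^{\us}:=(n!)^{-1/2}\,\Gamma(1-p_\eps)A_\eps^{\us}.
\end{gather*}
For the empty word, $\mu=0$ and $A_\eps^{\us}=1$. The $U_\eps^{\us}$ are the components of the factorization of Fock space into slow and fast particles; compare the maps $\check\Gamma$ of \cite{DG99}.

The operator $\Gamma(1-p_\eps)$ projects onto the kernel of $\dG(p_\eps)$, and
\[
\sum_{\us\in\Sigma^n}(A_\eps^{\us})^*A_\eps^{\us}=\prod_{j=0}^{n-1}\big(\dG(p_\eps)-j\big).
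\]
Hence $\sum_{\us\in\Sigma^n}(U_\eps^{\us})^*U_\eps^{\us}=\one_{\{\dG(p_\eps)=n\}}$, and each $U_\eps^{\us}$ extends to a contraction. If $0\le q\le1$ and $qp_\eps=0$, then $\Gamma(q)U_\eps^{\us}=U_\eps^{\us}\Gamma(p_\eps+q)$. Summing over all words, we get
\begin{equation}\label{eq:sum}
\Gamma(p_\eps+q)=\sum_{n\ge0}\sum_{\us\in\Sigma^n}(U_\eps^{\us})^*\,\Gamma(q)\,U_\eps^{\us}.
\end{equation}

The operator $A_\eps^{\us}\Pi_{\ell+n}$ is bounded uniformly in $\eps$, and it is unchanged by multiplication by $\Pi_\ell$ on the left.

\begin{lemma}\label{lm:slow}
For $\us\in\Sigma^n$, $\ell\ge0$ and $c\ge1$,
\[
\lim_{\eps\to0}\big\|A_\eps^{\us}\Pi_{\ell+n}R_c\Pi_{\ell+n}-\Pi_\ell R_{c+\mu(\us)}A_\eps^{\us}\Pi_{\ell+n}\big\|=0 .
\]
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. Let $n=1$, $\us=(\sigma)$, and let $\chi=1$ on the unit ball. For $u\in\cD(N^{1/2})$, the vector $(H+1)R_cu=u-(c-1)R_cu$ also lies in $\cD(N^{1/2})$. Inserting it in \eqref{eq:K} gives
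\[
p_\eps\bK_\chi(H+1)R_cu=\big(1+(c-1+\omega)R\big)p_\eps\ba R_cu-R\,p_\eps\ba u .
\]
The left side has norm at most $C\|p_\eps\jx^{-s}\|\,\|u\|$. Here $\|p_\eps\jx^{-s}\|\to0$, because $p_1\jx^{-s}$ is compact and $p_\eps\to0$ strongly. On the right we take the component $\sigma$ and replace $\omega$ by $m_\sigma$. Since $\ba R_c$ is bounded, the error is at most $C\eps^2\|u\|$. We then multiply by the contraction $(H+1)R_{c+m_\sigma}$, which is the inverse of $1+(c-1+m_\sigma)R$. The result is
\[
\|A_\eps^\sigma R_cu-R_{c+m_\sigma}A_\eps^\sigma u\|\le o(1)\|u\|,\qquad\eps\to0 .
\]
Taking $u\in\Ran\Pi_{\ell+1}$ and applying $\Pi_\ell$ proves the case $n=1$.

Thus $A_\eps^\sigma\Pi_{\ell+1}$ intertwines $\Pi_{\ell+1}R_c\Pi_{\ell+1}$ with $\Pi_\ell R_{c+m_\sigma}\Pi_\ell$, up to an error which tends to zero in norm. The operator $A_\eps^{\us}\Pi_{\ell+n}$ is a product of $n$ uniformly bounded operators of this type. Moving the resolvent through them one at a time gives the general case.
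\end{proof}

For $\varphi\in\cF$ define
\[
B_\eps^{\us}(\varphi):=(1\otimes\langle\varphi|)\,U_\eps^{\us}:\ \cF\to L^2(\R^{dn}).
\]
This operator is antilinear in $\varphi$ and has norm at most $\|\varphi\|$. It gives the amplitude for finding slow particles of the species $\us$, with the rest of the system in the state $\varphi$.

\begin{proposition}\label{prop:slow}
Let $\us$ be a word, $\mu=\mu(\us)$, $\varphi\in\cF$ and $E\ge0$. For every bounded continuous function $\theta$ on $[0,\infty)$,
\begin{equation}\label{eq:slow}
\lim_{\eps\to0}\Big\|\Big(B_\eps^{\us}(\varphi)\,\theta(H)-B_\eps^{\us}\big(\bar\theta(H+\mu)\varphi\big)\Big)P_E\Big\|=0 .
\end{equation}
\end{proposition}

\begin{proof}
We omit the superscript $\us$. Let $\zeta$ be continuous and compactly supported, with $0\le\zeta\le1$ and $\zeta=1$ on $[0,E']$, where $E'\ge E$. Replacing $\theta$ by $\theta\zeta$ does not change the first term in \eqref{eq:slow}. It changes the second by an amount which tends to zero as $E'\to\infty$, uniformly in $\eps$. So we may assume that $\theta$ vanishes at infinity.

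Both terms are bounded by $\|\theta\|_\infty\|\varphi\|$. The functions $(\cdot+c)^{-1}$, $c\ge1$, span a dense subspace of the continuous functions on $[0,\infty)$ vanishing at infinity, since a finite measure is determined by its Stieltjes transform. Hence we may assume that $\theta(H)=R_c$ and that $\varphi$ is a finite particle vector. By (H1), $\|(1-\Pi_\ell)P_E\|\le C\ell^{-1/2}$. So we may also replace $P_E$ by $\Pi_{\ell+n}$, where $\ell$ is arbitrary with $\Pi_\ell\varphi=\varphi$.

Since $\Gamma(1-p_\eps)\to1$ strongly, we have for each fixed $\varphi'\in\cF$
\[
B_\eps(\varphi')\Pi_{\ell+n}=(n!)^{-1/2}(1\otimes\langle\varphi'|)A_\eps\Pi_{\ell+n}+o(1)
\]
in norm. Use this for $\varphi'=\varphi$ and $\varphi'=R_{c+\mu}\varphi$, and note that $B_\eps(\varphi)=B_\eps(\varphi)\Pi_{\ell+n}$. The claim then follows from Lemma \ref{lm:slow}.
\end{proof}

\subsection{Compactness modulo slow particles}\label{subsec:compact}

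Fix $E\ge0$. Let $\varrho$ be a state, not necessarily normal, on the algebra of bounded operators on $\Ran P_E$. If $Q$ is a form which is bounded on $\Ran P_E$, we write $\varrho(Q)$ for $\varrho(P_EQP_E)$. If $B$ maps $\Ran P_E$ boundedly into a Hilbert space, we put
\[
|B|_\varrho:=\varrho\big((BP_E)^*BP_E\big)^{1/2}.
\]
This is a seminorm. It satisfies $|B|_\varrho\le\|BP_E\|$ and $|B'B|_\varrho\le\|B'\|\,|B|_\varrho$.

The inequality $1-\Gamma(q)\le\dG(1-q)$ is used for compactness in G\'erard's proof of the existence of ground states \cite{Ge00}. We use it in a form which leaves the slow particles unconstrained.

\begin{proposition}\label{prop:compact}
No state $\varrho$ has both of the following properties.
\begin{itemize}
\item[(A)] $\lim_{r\to\infty}|\one_{\{|x|\ge r\}}\chi(k)\ba|_\varrho=0$ for all $\chi\in C_0^\infty(\R^d\setminus\{0\})$.
\item[(B)] $\lim_{\eps\to0}|B_\eps^{\us}(\varphi)|_\varrho=0$ for all $\varphi\in\cF$ and all words $\us$, including the empty one.
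\end{itemize}
\end{proposition}

\begin{proof}
Suppose that (A) and (B) hold. Let $0<\delta<1$ and $r>0$. Choose $\chi\in C_0^\infty(\{|k|>\delta/2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{\delta\le|k|\le1/\delta\}$. The operator
\[
q:=\chi(k)\one_{\{|x|<r\}}\chi(k)
\]
is compact, $0\le q\le1$, and $qp_\eps=0$ for $\eps<\delta/2$. By \eqref{eq:sum}, for every $\ell\ge1$,
\[
\Gamma(p_\eps+q)\le\frac N\ell+\sum_{n\le\ell}\sum_{\us\in\Sigma^n}(U_\eps^{\us})^*\,\Gamma(q)\Pi_\ell\,U_\eps^{\us}.
\]
The operator $\Gamma(q)\Pi_\ell$ is positive, compact and independent of $\eps$. It is therefore a norm limit of finite sums $\sum_j|\varphi_j\rangle\langle\varphi_j|$. By (B), the value of $\varrho$ on the double sum tends to zero with $\eps$. Since $\varrho(N)<\infty$ and $\ell$ is arbitrary,
\begin{equation}\label{eq:zero}
\lim_{\eps\to0}\varrho\big(\Gamma(p_\eps+q)\big)=0 .
\end{equation}

On the other hand, $1-\Gamma(p_\eps+q)\le\dG(1-p_\eps-q)$, and
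\[
1-p_\eps-q\le(p_\delta-p_\eps)+\delta^\tau\omega^\tau+\chi\one_{\{|x|\ge r\}}\chi .
\]
The function $\nu(\eps):=\varrho(\dG(p_\eps))$ is finite, nonnegative and nondecreasing, so it has a limit $\nu(0+)$. Apply $\varrho$, let $\eps\to0$ and use \eqref{eq:zero}. This gives
\[
1\le\nu(\delta)-\nu(0+)+\delta^\tau\varrho(N_\tau)+|\one_{\{|x|\ge r\}}\chi\ba|_\varrho^2 .
\]
By (H1), $\varrho(N_\tau)<\infty$. Letting first $r\to\infty$ and then $\delta\to0$, we obtain $1\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:AC}}\label{subsec:proof}

\begin{proof}[Proof of {\rm(a)}]
By Propositions \ref{prop:fields} and \ref{prop:fock}, it is enough to show that $\cK_E^\pm\subset\Hpp$ for all $E$. Suppose that this fails. Since $\cK_E^\pm$ reduces $H$, it then contains a unit vector $u\perp\Hpp$. Let $\varrho$ be a weak$^*$ cluster point, as $T\to\infty$, of the states
\[
Q\mapsto\frac1T\int_0^T\langle e^{\mp itH}u,Q\,e^{\mp itH}u\rangle\,dt .
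\]
Then $|Be^{-itH}|_\varrho=|B|_\varrho$ for all $t$ and $B$, and $|\theta(H)|_\varrho=\|\theta(H)u\|$. Proposition \ref{prop:fast} gives (A). We show that (B) holds as well, which contradicts Proposition \ref{prop:compact}. Fix a word, with mass $\mu$, and omit it from the notation. By antilinearity and density, there are two cases to consider.

Suppose first that $H\varphi=\lambda\varphi$. Let $0\le\theta\le1$ be continuous with $\theta(\lambda+\mu)=1$. By Proposition \ref{prop:slow},
\[
\limsup_{\eps\to0}|B_\eps(\varphi)|_\varrho=\limsup_{\eps\to0}|B_\eps(\varphi)\theta(H)|_\varrho\le\|\varphi\|\,\|\theta(H)u\| .
\]
The spectral measure of $u$ has no atoms. So the right side tends to zero as the support of $\theta$ shrinks to $\{\lambda+\mu\}$.

Suppose next that $\varphi\perp\Hpp$. By the invariance of $\varrho$ and Proposition \ref{prop:slow}, for each $t$,
\[
|B_\eps(\varphi)|_\varrho^2=|B_\eps(\varphi)e^{-itH}|_\varrho^2=|B_\eps(e^{itH}\varphi)|_\varrho^2+o(1),\qquad\eps\to0 .
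\]
The error is continuous in $t$ and bounded by $\|\varphi\|^2$. Average over $t\in[0,T]$ and use dominated convergence. With $M_T:=\frac1T\int_0^T|e^{itH}\varphi\rangle\langle e^{itH}\varphi|\,dt$, we find
\[
\limsup_{\eps\to0}|B_\eps(\varphi)|_\varrho^2=\limsup_{\eps\to0}\varrho(U_\eps^*M_TU_\eps)\le\|M_T\| .
\]
As in the proof of the RAGE theorem \cite{RS3}, Wiener's theorem gives
\[
\|M_T\|^2\le\|M_T\|_{\mathrm{HS}}^2=\frac1{T^2}\int_0^T\!\!\int_0^T|\langle\varphi,e^{i(t-t')H}\varphi\rangle|^2\,dt\,dt'\to0,\qquad T\to\infty .
\]
This proves (B), and hence (a).
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Suppose that $(u_j)$ is an infinite orthonormal sequence with $Hu_j=\lambda_ju_j$ and $\lambda_j\to\lambda\notin\cT$. Choose $E\ge\sup_j\lambda_j$, and let $\varrho$ be a weak$^*$ cluster point of the states $\langle u_j,\cdot\,u_j\rangle$. Each $u_j$ lies in $\cK_E^+$, and for $u=u_j$ the norm in \eqref{eq:fast} does not depend on $t$. The constant in \eqref{eq:fast} does not depend on $j$. Hence (A) holds.

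For the empty word, $B_\eps(\varphi)$ is a bounded linear functional. Since $u_j\to0$ weakly, $|B_\eps(\varphi)|_\varrho=0$. For a nonempty word of mass $\mu$, let $0\le\theta\le1$ be continuous with $\theta(\lambda)=1$. Then $|1-\theta(H)|_\varrho=0$, and Proposition \ref{prop:slow} gives
\[
\limsup_{\eps\to0}|B_\eps(\varphi)|_\varrho\le\|\theta(H+\mu)\varphi\| .
\]
Since $\lambda\notin\cT$, the number $\lambda-\mu$ is not an eigenvalue. So the right side tends to zero as the support of $\theta$ shrinks to $\{\lambda\}$. Thus (B) holds, contrary to Proposition \ref{prop:compact}. This proves the statement about eigenvalues.

In particular $\overline{\sigma_{\mathrm{pp}}(H)}\subset\sigma_{\mathrm{pp}}(H)\cup\cT$. Hence $\cT$ is the union of the closed sets $\overline{\sigma_{\mathrm{pp}}(H)}+\mu(\us)$ over all nonempty words. This union is locally finite, so $\cT$ is closed. It is countable because $\cF$ is separable.
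\end{proof}

\begin{proof}[Proof of {\rm(c)}]
By (a), $H$ is unitarily equivalent to the direct sum of the operators $\lambda+H_0$, where $\lambda$ runs over the eigenvalues of $H$ with multiplicity. We have $H_0\Omega=0$, and $H_0$ is purely absolutely continuous on $\Omega^\perp$, with spectrum $[m,\infty)$. Hence $H$ has no singular continuous spectrum. Its spectrum below $m$ is that of $H|_{\Hpp}$, which is discrete there by (b), since $\cT\subset[m,\infty)$. So $0=\inf\sigma(H)$ is an eigenvalue, and $\sigma_{\mathrm{ess}}(H)=[m,\infty)$.
\end{proof}

\end{document}
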